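\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=29mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}

\newcommand{\eps}{\varepsilon}
\newcommand{\Eq}{\operatorname{Eq}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}

\title{The Post Correspondence Problem for free groups is decidable in rank two and undecidable in rank three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
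\maketitle

\begin{abstract}
We prove that the Post Correspondence Problem for homomorphisms from the free group of rank $n$ to a free group is decidable if and only if $n\leq2$. In rank three it is undecidable even when one homomorphism is a fixed embedding onto a subgroup of index two in $F_2$ and the other varies only by conjugation. In a larger fixed rank, we show that the problem is undecidable when both homomorphisms are injective and both images have index two. As an application, we obtain a free subgroup of rank three in $\SL_4(\Z)$ whose stabilizer and orbit problems are undecidable.
\end{abstract}

\section{Introduction}

Let $F_n$ be the free group of rank $n$. An instance of the \emph{Post Correspondence Problem for free groups} (PCP) \emph{in rank $n$} is a pair of homomorphisms $g,h$ from $F_n$ to a finitely generated free group. The question is whether the equalizer
\[
\Eq(g,h)=\{x\in F_n\mid g(x)=h(x)\}
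\]
is nontrivial. Carvalho \cite{Car26} recently proved that this is undecidable, even if $h$ is injective and its image has finite index. In his reduction the rank and the index both grow with the cyclic tag system being simulated.

For free monoids, the number of generators needed for undecidability has been studied for decades. Ehrenfeucht, Karhum\"aki and Rozenberg solved the case of two generators \cite{EKR82}. Neary proved undecidability for five \cite{Nea15}, and a recent preprint lowers this to four \cite{Four26}. To our knowledge the case of three is open. For free groups we determine the exact threshold.

\begin{thmA}
The PCP for free groups in rank $n$ is decidable if and only if $n\leq2$. For every $n\geq3$ it is undecidable even if the target is $F_2$ and $h$ is injective.
\end{thmA}

The undecidable instances are very simple.

\begin{thmB}
There is an integer $k$ with the following property. Let $g,h\colon F_3\to F(a,b)$ send a basis of $F_3$ to
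\[
(b,\ a,\ a^{-k}b^4a^k)\qquad\text{and}\qquad(a,\ b^2,\ bab^{-1}),
\]
respectively. No algorithm decides, given $w\in F(a,b)$, whether $w\,g(x)\,w^{-1}=h(x)$ for some $x\neq1$.
\end{thmB}

\paragraph{Fixed subgroups and positive results.}
The map $h$ in Theorem~B is injective and its image has index two. This index is optimal. If it is one, the equalizer is the fixed subgroup of the endomorphism $h^{-1}g$, which is computable by work of Bogopolski and Maslakova \cite{BM16} and Mutanguha \cite{Mut22}.

In rank two, Ciobanu and Logan computed fixed subgroups of endomorphisms \cite{CL22}, and Logan proved that $\Eq(g,h)$ has rank at most two when $h$ is injective \cite{Log22}. We know of no earlier algorithm for arbitrary pairs in rank two. Relations among variants of the problem are studied in \cite{CL21}.

\paragraph{Pairs of monomorphisms.}
Neither the theorem of \cite{Car26} nor Theorem~B provides an injective $g$. The next result imposes the same hypothesis on both maps, again with the optimal index.

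\begin{thmC}
There are a finitely generated free group $F$ and monomorphisms $g,h\colon F_n\to F$, both with image of index two, such that no algorithm decides, given $w\in F$, whether $w\,g(x)\,w^{-1}=h(x)$ for some $x\neq1$.
\end{thmC}

The rank in Theorem~C is fixed but large. We do not determine the least rank in which the problem is undecidable for two monomorphisms.

\paragraph{Integral matrix groups.}
Bogopolski, Martino and Ventura found subgroups of $\operatorname{GL}_4(\Z)$ with undecidable orbit problem \cite{BMV10}, and \v Suni\'c and Ventura found free ones in dimension six \cite{SV12}. Carvalho showed that the stabilizer problem is undecidable for free subgroups of $\SL_4(\Z)$ given as part of the input. Theorem~B and his representation give a single three-generator example for both problems.

\begin{thmD}
There are a free subgroup $G\leq\SL_4(\Z)$ of rank three and a vector $u_*\in\Z^4$ such that, given $u\in\Z^4$, it is undecidable whether $\operatorname{Stab}_G(u)\neq\{1\}$, and it is undecidable whether $u\in Gu_*$. In particular, $\Z^4\rtimes G$ has unsolvable conjugacy problem.
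\end{thmD}

\paragraph{Outline of the proof of the main result.}
From \cite{Car26} we take the idea of running a queue on an inverse transducer, with a step counter that prevents repetition unless the computation halts. The underlying graph goes back to Goldstein and Turner \cite{GT86}. Our transducer has only two letters and two states, and resembles the recursion defining the Basilica group \cite{GZ02}. We therefore store the program in the exponents of the queue, whose number of syllables never changes. Some exponents are clocks with periodic $2$-adic expansions, and others hold counters in their $2$-adic valuations. A counter that reaches zero briefly changes the state of the transducer. This causes carries in the clocks, which in turn modify the other counters.

In rank two we study the domains and images of the powers of the partial map $gh^{-1}$. Similar iterations appear in \cite{EKR82,Log22}. We show that, unless these subgroups stabilize or become cyclic, they are eventually obtained from one another by taking powers of basis elements. The problem then reduces to linear equations over $\Z$.

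Section~2 contains preliminaries. We prove Theorem~B in Section~3 and complete the proof of Theorem~A in Section~4. Theorems~C and~D are proved in Sections~5 and~6.

\section{Preliminaries and notation}

Maps act on the left, $\N$ contains $0$, and the elements of $\Z/2$ are identified with the integers $0$ and $1$.

\subsection{Transducers with two states}

A \emph{transducer} on a free group $F$ consists of a homomorphism $\chi\colon F\to\Z/2$ and a map $\lambda\colon\Z/2\times F\to F$ such that
\[
\lambda(e,xy)=\lambda(e,x)\,\lambda(e+\chi(x),y).
\]
On reading $x$ in state $e$, it writes $\lambda(e,x)$ and moves to state $e+\chi(x)$. A transducer can be prescribed arbitrarily on a basis, or factor by factor on a free product. The restriction $\theta$ of $\lambda(0,\cdot)$ to $H=\ker\chi$ is a homomorphism. For $w\in F$ put $\theta_w(x)=w\theta(x)w^{-1}$. The fixed subgroup $\Fix(\theta_w)$ is the equalizer of $\theta_w$ and the inclusion $H\to F$.

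The \emph{run} of $w$ is the sequence defined by
\[
(e_0,w_0)=(0,w),\qquad (e_{j+1},w_{j+1})=\bigl(e_j+\chi(w_j),\lambda(e_j,w_j)\bigr).
\]
Thus the transducer reads $w_0w_1w_2\cdots$ from the front of a queue and appends its output at the back.

\begin{lemma}\label{lem:run}
Let $F=G_1*\cdots*G_r$, and suppose that each map $\lambda(e,\cdot)$ sends each factor into a factor. Suppose that all $w_j$ have the same positive number of syllables, and that the last syllable of $w_j$ and the first syllable of $w_{j+1}$ always lie in different factors. Then $\Fix(\theta_w)\neq\{1\}$ if and only if $\{w_j\mid j\in\N\}$ is finite.
\end{lemma}

\begin{proof}
Put $p_j=w_0\cdots w_{j-1}$ and $\Theta(u)=w\lambda(0,u)$. Then
\begin{equation}\label{eq:Theta}
\chi(p_j)=e_j,\qquad \Theta(p_j)=p_{j+1},\qquad \Theta(xu)=\theta_w(x)\Theta(u)\quad(x\in H,\ u\in F).
\end{equation}
If the set is finite, then $(e_i,w_i)=(e_j,w_j)$ for some $i<j$. The element $x=p_jp_i^{-1}\in H$ is nontrivial, and $\theta_w(x)=p_{j+1}p_{i+1}^{-1}=x$.

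Conversely, let $1\neq x\in\Fix(\theta_w)$ and put $x_j=p_j^{-1}xp_j$. Applying $\Theta$ to $xp_j=p_jx_j$ gives $x_{j+1}=\lambda(e_j,x_j)$, so $x_j$ has at most as many syllables as $x$. Let $s_1s_2\cdots$ be the sequence of syllables of $w_0w_1\cdots$. For large $j$, the normal form of $xp_j$ arises from that of $p_j$ by replacing a prefix $s_1\cdots s_t$ with a normal form $u$, where $t$ and $u$ do not depend on $j$. The normal form of $p_jx_j$ differs from that of $p_j$ only in a bounded number of final syllables. Hence $us_{t+1}s_{t+2}\cdots$ and $s_1s_2\cdots$ are the same sequence. If $u$ had $t$ syllables, then $x=1$. So the sequence is eventually periodic, and there are finitely many $w_j$.
\end{proof}

\subsection{Counter programs}

Consider $n$ counters with values $X=(X_0,\ldots,X_{n-1})\in\N^n$, and let $\eps_i$ be the $i$-th unit vector. An \emph{instruction} is a triple $(i,v,c)$ with $v\in\N^n$, $v_i=0$ and $c\in\Z^n$. It \emph{tests} counter $i$ and acts by
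\[
X\longmapsto
\begin{cases}
X+v+c&\text{if }X_i>0,\\
X+2\eps_i+c&\text{if }X_i=0.
\end{cases}
\]
A \emph{program} is a finite list of instructions, executed cyclically forever. A computation is \emph{legal} if it stays in $\N^n$. This model is similar in spirit to the Waterfall Model, a programming language due to ais523.

\begin{lemma}\label{lem:program}
There are an undecidable set $\mathcal K\subseteq\N$, a program with an odd number of counters, a vector $X_*$, and a computable sequence of initial vectors $X(\nu)$ with legal computations, such that the following holds. If $\nu\in\mathcal K$, every sufficiently late cycle of the computation from $X(\nu)$ starts at $X_*$. If $\nu\notin\mathcal K$, the computation is unbounded.
\end{lemma}

\begin{proof}
By testing a counter that is always $1$, we can add constant vectors. Call a counter $f$ a \emph{flag} if $X_f\in\{0,1\}$. The following operations are available. Each is legal whenever its final result is nonnegative.
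\begin{enumerate}[label=(\arabic*)]
\item For a flag $f$, the instruction $(f,v,-\eps_f)$ adds $X_fv$ and replaces $X_f$ by $1-X_f$. If it is followed by $(f,v',-\eps_f-v')$, the total effect is to add $X_f(v-v')$. So we can negate a flag, and we can add $X_fd$ for any $d\in\Z^n$ with $d_f=0$.
\item Let $X_f=0$ and $i\neq f$. Execute $(i,\eps_f,0)$, add $2X_f\eps_i$, and subtract $2\eps_i$. This sets $X_f=1$ if $X_i>0$, and changes nothing else.
\item Let $f$ be a flag and $f'$ a spare counter with value $0$. Add $2X_f\eps_{f'}$, negate $f$, and execute $(f',\eps_f,-\eps_f-2\eps_{f'})$. This sets $X_f=0$ and changes nothing else.
\end{enumerate}
To compute the disjunction of two flags, add both to a spare counter, apply (2), and subtract them again. Hence every Boolean function of flags can be computed.

Take a register machine with a single halting state and an undecidable halting set $\mathcal K$ \cite{Min67}. Add a register that increases at each step before halting. In the halting state, let the machine repeatedly decrease every nonzero register. Represent the registers by counters and the states by flags. One cycle of the program first computes a flag for each combination of a state and a set of vanishing registers. It then uses (1) to perform the corresponding step, and erases the auxiliary flags by (3). An unused counter makes $n$ odd if necessary.
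\end{proof}

\subsection{Subgroups of rank two}\label{sec:ranktwo}

We use Stallings graphs and the standard algorithms for finitely generated subgroups of free groups \cite{Sta83}, together with two published results.
\begin{enumerate}[label=(F\arabic*)]
\item If $J$ and $J'$ are subgroups of rank two of a free group, then $J\cap uJ'u^{-1}$ has rank at most two, and it has rank two for at most one double coset $JuJ'$. This is a case of the strengthened Hanna Neumann inequality \cite{Tar92,Mineyev12}.
\item The fixed subgroup of an endomorphism of $F_2$ is computable \cite{CL22}.
\end{enumerate}

\section{Construction of a queue from a counter program}

In this section we prove Theorem~B. Let $F=F(a,b)$, and let $K=2k+1$ be a positive odd integer, to be chosen below. Define a transducer by $\chi(a)=0$, $\chi(b)=1$ and
\[
\lambda(0,a)=b,\qquad\lambda(1,a)=b^4,\qquad\lambda(0,b)=a^{-k},\qquad\lambda(1,b)=a^{k+1}.
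\]
Then $\theta$ sends the basis $a,b^2,bab^{-1}$ of $H$ to $b,a,a^{-k}b^4a^k$.

We write exponents as $Ku$ with $u\in K^{-1}\Z$, and regard $u$ as a $2$-adic integer. It has a parity, a valuation $\val(u)$, and a sequence of binary digits, which we write with the least significant digit first. We have
\begin{equation}\label{eq:syllables}
\lambda(e,a^{Ku})=b^{K4^eu},\qquad \lambda(e,b^{Ku})=a^{K(u+e-e')/2},
\end{equation}
where $e'\equiv e+u\pmod2$ is the state after reading $b^{Ku}$. Indeed, both formulas hold for $Ku=1$ and are compatible with products.

\subsection{Cells}

Fix the program of Lemma~\ref{lem:program}, with $n$ counters and $\ell$ instructions. A \emph{cell} is a triple $(y,x,z)$ in $K^{-1}\Z$. It appears in the queue as either $a^{Ky}b^{Kx}a^{Kz}$ or $b^{Ky}a^{Kx}b^{Kz}$. Reading the first form is called a \emph{test}, and reading the second an \emph{update}. Each operation receives a state $e$, returns a state $e'$, and writes the cell in the other form. By \eqref{eq:syllables}, the rules are
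\begin{align*}
\text{test:}\quad&(y,x,z)\mapsto\Bigl(4^ey,\ \frac{x+e-e'}2,\ 4^{e'}z\Bigr),&&e'\equiv e+x,\\
\text{update:}\quad&(y,x,z)\mapsto\Bigl(\frac{y+e-f}2,\ 4^fx,\ \frac{z+f-e'}2\Bigr),&&f\equiv e+y,\quad e'\equiv f+z,
\end{align*}
with $e',f\in\{0,1\}$ and congruences modulo $2$.

The initial word will be a product of $3n$ cells in alternating forms, starting with the first form. Since $3n$ is odd, tests and updates alternate forever. Number the operations by \emph{times} $0,1,2,\ldots$. We can number the cells $p=0,\ldots,3n-1$ so that
\[
\text{cell $p$ is tested at time }2p+6nr\text{ and updated at time }2p+6nr+3n.
\]
These two operations form \emph{step $r$} of the cell. The cells with $2p>3n$ begin with the update of step $-1$. Counter $j$ will be stored in each of the cells $j$, $j+n$ and $j+2n$.

Call a step \emph{passive} if it begins with $z=-y$ and $x$ even. The rules give the following description of a passive step.
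\begin{itemize}
\item Both operations return the state they receive and preserve the relation $z=-y$.
\item If the test receives $1$, it puts two zeros in front of the digits of $y$.
\item The update adds the state it receives to $y$, and then removes the first digit $f$.
\item Over the whole step, $x$ is doubled if $f=1$ and halved if $f=0$.
\end{itemize}

\subsection{Signals and clocks}

When counter $i$ is found to be zero, the operations that return $1$ will be, up to a shift, those at the integer times in
\[
\Pi_i=2i+\bigl([12n,14n)\cup[26n,28n)\cup[40n,42n)\bigr).
\]
This set meets every residue class modulo $6n$ exactly once. An operation in the closure of one of the three intervals belongs to one of the steps $1,\ldots,7$ of its cell.

Let $p\not\equiv i\pmod n$. Since $n$ is odd, no operation of cell $p$ occurs at an endpoint of these intervals. Exactly one of its tests lies in $\Pi_i$, say in step $\alpha$. Exactly one of its updates does, say in step $\gamma$. If $\alpha\leq\gamma$, these two operations are at least $3n$ apart. They then lie in different intervals, so they are more than $12n$ apart, and $\alpha\leq\gamma-2$. Put
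\[
\delta=\delta(i,p)=\begin{cases}\gamma&\text{if }\gamma<\alpha,\\ \gamma-2&\text{if }\alpha\leq\gamma-2.\end{cases}
\]

Let $W=8+4\max v_j$, the maximum being over all instructions and coordinates. Consider an instruction $I=(i,v,c)$ and a cell $p$, and let $j=p\bmod n$. Put $\beta=2$ if $j=i$, and $\beta=W+4$ otherwise. Define $\beta'$ in the same way for the instruction following $I$. Set
\[
m=4v_j,\qquad s=4c_j+\frac{P+\beta'-\beta}2,
\]
where $P$ is a fixed even integer so large that $0<s<P-W$ for all $I$ and $p$. The \emph{block} of $I$ in cell $p$ is the following string of $P$ digits:
\begin{equation}\label{eq:block}
0^\delta\,1^m\,0^{W-\delta-m}\,1^s\,0^{P-W-s}\quad\text{if }j\neq i,
\qquad
0^8\,1^s\,0^{P-8-s}\quad\text{if }j=i.
\end{equation}
Let $Y$ be the $2$-adic integer whose digits are the blocks, in cell $p$, of $I$ and of all subsequent instructions in cyclic order. These digits have period $\ell P$. Finally, put
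\[
K=(2^{16}-1)(2^{\ell P}-1),\qquad
\xi_p=\begin{cases}7/(2^{16}-1)&\text{if }p<n,\\-3/(2^{16}-1)&\text{if }p\geq n.\end{cases}
\]
The \emph{code} of the pair $(I,X)$ in cell $p$ is the triple
\[
\bigl(Y,\ 2^{8X_j+\beta}\xi_p,\ -Y\bigr).
\]
Its entries lie in $K^{-1}\Z$, and $K$ depends only on the program.

Let $w(X)$ be the word in which every cell holds the code $(Y,x,-Y)$ of the first instruction and $X$, except that the cells with $2p>3n$ hold $(2Y,x,-2Y)$. An update receiving state $0$ turns the latter triple into the code and returns $0$.

\subsection{The simulation}

Consider a legal computation, in which the instruction $I_t$ is applied to the vector $X^t$ for $t=0,1,\ldots$. Put $r_0=0$. Put $r_{t+1}=r_t+P+2$ if $I_t$ finds its counter equal to zero, and $r_{t+1}=r_t+P$ otherwise. Let $\Pi$ be the union of the sets $6nr_t+\Pi_i$ over those $t$ for which $I_t$ finds its counter $i$ equal to zero. The \emph{prescribed state} after time $\tau$ is $1$ if $\tau\in\Pi$, and $0$ otherwise.

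\begin{lemma}\label{lem:simulation}
Let a cell of $w(X^0)$ evolve on its own, with every operation receiving the prescribed state. Then every operation returns the prescribed state, and no entry of the cell ever vanishes. Just before step $r_t$, the cell holds the code of $(I_t,X^t)$.
\end{lemma}

\begin{proof}
We argue by induction on $t$, renumbering the steps so that $r_t=0$. Write $I_t=(i,v,c)$, $X=X^t$ and $X'=X^{t+1}$. Let $p$ be the cell and $j=p\bmod n$.

\emph{Case 1: $X_i>0$.} All prescribed states in the next $P$ steps are $0$. While the steps are passive, the cell removes the digits of \eqref{eq:block} one at a time, and $\val(x)$ rises by one for each $1$ and falls by one for each $0$. Initially $\val(x)\geq W+4$ if $j\neq i$, and $\val(x)\geq10$ if $j=i$. So the valuation stays positive until the string $1^s$ is reached. It then rises, and afterwards falls to
\[
8X_j+\beta+2(m+s)-P=8X_j'+\beta'\geq2.
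\]
Hence all $P$ steps are passive, and they produce the required code.

\emph{Case 2: $X_i=0$ and $j\neq i$.} Since $\val(x)\geq W+4$, the first $W+2$ steps are passive. Only the test of step $\alpha$ and the update of step $\gamma$ receive $1$. The former inserts two zeros into $y$. By the choice of $\delta$, the latter occurs exactly when the unread digits begin with the string $1^m0$ of \eqref{eq:block}. Adding $1$ turns this string into $0^m1$.

Thus exactly one of the first $W+2$ digits removed is a $1$. At that point $\val(x)$ has fallen by $W$, and the unread part of the block is $1^s0^{P-W-s}$. As in Case~1 the remaining steps are passive, and the final valuation is
\[
8X_j+\beta+2s-P=8(X_j+c_j)+\beta'=8X'_j+\beta'.
\]

\emph{Case 3: $X_i=0$ and $j=i$.} Here $x=4\xi_p=x^\circ+2^{18}\xi_p$, where $x^\circ=-28$ for $p=i$ and $x^\circ=12$ for the other two cells. During steps $0,\ldots,7$ both $y$ and $z$ are even. So each update returns the state $e$ it receives, halves $y$ and $z$, and multiplies $x$ by $4^e$. The updates receiving $1$ occur at times $2i+13n$, $2i+27n$ and $2i+41n$.

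The second summand of $x$ remains even throughout these steps. The table gives the first summand just before each test. A star marks the step whose update receives $1$.
\[
\begin{array}{l|rrrrrrrrr}
\text{step}&0&1&2&3&4&5&6&7&8\\\hline
p=i&-28&-14&\mathbf{-7}&-4&-2^*&-4&-2&\mathbf{-1}&0\\
p=i+n&12&6&\mathbf{3}&2&\mathbf{1}&0&0^*&0&0\\
p=i+2n&12&6^*&12&6&\mathbf{3}&2&\mathbf{1}&0&0
\end{array}
\]
The tests that change the state are the six with odd entries, shown in bold. Row by row, their times are $2i$ plus
\[
12n,\ 42n;\qquad 14n,\ 26n;\qquad 28n,\ 40n.
\]
These are exactly the endpoints of the intervals of $\Pi_i$, so every operation returns the prescribed state.

Each of the three cells has one test from state $0$ to $1$, which multiplies $z$ by $4$, and one from $1$ to $0$, which multiplies $y$ by $4$. Just before step $8$ it therefore holds $(2^{-6}Y,2^{12}\xi_p,-2^{-6}Y)$. This is what it would hold just before step $6$ in Case~1, had $X_i$ been $2$. Since $X_i'=2+c_i$, the calculation in Case~1 shows that it holds the required code just before step $P+2$.

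In all cases $y$ has infinitely many nonzero digits, and $z$ is $-y$ times a power of $4$. The entry $x$ is an integer plus $2^d\xi_p$ for some $d\geq0$, so it is not an integer. Hence no entry vanishes.
\end{proof}

\begin{theorem}\label{thm:three}
Let $w=w(X(\nu))$. Then $\Fix(\theta_w)\neq\{1\}$ if and only if $\nu\in\mathcal K$. In that case $w(X_*)=x^{-1}w\,\theta(x)$ for some $x\in H$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:simulation} and induction on time, the actual states of the transducer are the prescribed ones. Each word $w_j$ in the run of $w$ has $9n$ syllables. It begins and ends with a power of $a$ when $j$ is even, and with a power of $b$ when $j$ is odd. So Lemma~\ref{lem:run} applies to $F=\langle a\rangle*\langle b\rangle$.

If $\nu\notin\mathcal K$, the valuations of the exponents are unbounded, and $\Fix(\theta_w)$ is trivial. If $\nu\in\mathcal K$, only finitely many codes occur, so there are finitely many $w_j$ and $\Fix(\theta_w)$ is nontrivial. Every block ends in $0$, so at the start of a late cycle we have $(e_j,w_j)=(0,w(X_*))$ with $j=2r_t$. By \eqref{eq:Theta}, $p_j\in H$ and $w_j=p_j^{-1}w\,\theta(p_j)$.
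\end{proof}

In Theorem~B the map $h$ is an isomorphism onto $H$ and $g=\theta h$. Theorem~B therefore follows from Theorem~\ref{thm:three}.

\section{The Post Correspondence Problem in rank two}

We first solve two special kinds of instances, and then reduce the general problem to them. Let $L$ be free of rank two and $J\leq L$. Call a monomorphism $\psi\colon J\to L$ \emph{special} if $L$ has a basis $p,q$ for which one of the following holds, with $m,n\geq1$.
\begin{enumerate}[label=(\Roman*)]
\item $J=\langle p^m,q^n\rangle$, and each of $\psi(p^m)$ and $\psi(q^n)$ is conjugate in $L$ to a power of $p$ or of $q$.
\item $J=\langle p^m,q\rangle$, and $\psi(p^m)$ is conjugate in $L$ to $p^{m'}$, where $m\nmid m'$.
\end{enumerate}
In the Bass--Serre tree of $\langle p\rangle*\langle q\rangle$ we identify the edges with the elements of $L$. The edges of the minimal subtree of $\langle p^m,q^n\rangle$ are then exactly the elements of this subgroup.

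\subsection{Special monomorphisms}

\begin{lemma}\label{lem:typeI}
Given $\psi$ and a basis as in \textup{(I)}, one can decide whether $\Fix(\psi)$ is trivial.
\end{lemma}

\begin{proof}
Let $T$ be the Bass--Serre tree of $\langle p\rangle*\langle q\rangle$, and $T_J$ the minimal subtree of $J$. Since $\psi$ is injective, the vertices fixed by $\psi(p^m)$ and $\psi(q^n)$ are at some distance $\ell\geq1$. Sending the edge $1$ to the segment between them defines a $\psi$-equivariant map $f\colon T_J\to T$. Edge stabilizers are trivial, so $f$ is locally injective and multiplies distances by $\ell$.

Let $o$ be the vertex fixed by $p$, and put $\Delta=d(o,f(o))$. Suppose that $1\neq x\in\Fix(\psi)$, so that $x$ commutes with $f$. We claim that some nontrivial fixed element moves $o$ by at most $4\Delta+2$.

Suppose first that $x$ is elliptic. Its unique fixed vertex $v$ lies in $T_J$, and $f(v)=v$. If $\ell\geq2$, then $\ell\,d(o,v)\leq\Delta+d(o,v)$. Hence $d(o,v)\leq\Delta$, and $x$ itself satisfies the claim. If $\ell=1$, the fixed vertices of $f$ span a subtree at distance $\Delta/2$ from $o$. This subtree contains $v$, so it contains a vertex of the same type as $v$ within distance $\Delta+1$ of $o$. Write that vertex as $yv$ with $y\in J$. Then $\psi(y)v=yv$, so $y^{-1}\psi(y)$ lies in the cyclic stabilizer of $v$ and commutes with $x$. Thus $yxy^{-1}$ is fixed and satisfies the claim.

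Now suppose that $x$ is hyperbolic, with axis $A$. Then $f(A)=A$, $\ell=1$, and $f$ translates $A$ by some $\tau\in\Z$. Let $g_i\in J$, for $i\in\Z$, be the consecutive edges of $A$. Equivariance gives $g_{i+\tau}=\psi(g_i)u$, where $u$ is the image of the edge $1$. If $\tau=0$, the elliptic element $g_1g_0^{-1}$ is fixed, and the previous case applies.

Let $\tau\neq0$. Each $g_i^{-1}g_{i+1}$ is a power of $p$ or of $q$, alternately, with some exponent $t_i\neq0$. The sequence $(t_i)$ is periodic, and the ratio $t_{i+\tau}/t_i$ depends only on the parity of $i$. So $t_i,t_{i+2\tau},t_{i+4\tau},\ldots$ is a periodic geometric progression, which forces $t_{i+4\tau}=t_i$. Therefore $x'=g_{4\tau}g_0^{-1}$ translates $A$ by $4\tau$, and $\psi(x')=g_{5\tau}g_\tau^{-1}=x'$. Since $\Delta=|\tau|+2d(o,A)$, we have $d(o,x'o)\leq4\Delta$. This proves the claim.

It now suffices to examine alternating products $x$ of at most $4\Delta+3$ powers of $p^m$ and $q^n$, with unknown nonzero exponents. By (I), $\psi(x)x^{-1}$ is a product of powers of $p$ and $q$ whose exponents are affine functions of the unknowns. A nonempty alternating product is trivial if and only if some exponent vanishes and the shorter product obtained by deleting that power is trivial. So $\psi(x)=x$ is equivalent to a computable finite disjunction of linear systems. Their solvability in nonzero integers is decidable.
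\end{proof}

\begin{lemma}\label{lem:typeII}
Given $\psi$ and a basis as in \textup{(II)}, one can decide whether $\Fix(\psi)$ is trivial.
\end{lemma}

\begin{proof}
Put $\kappa=m'/m\notin\Z$. Compose $\psi$ with an inner automorphism of $L$ to obtain $\psi'$ with $\psi'(p^m)=p^{m'}$. Write $\psi'(q)=p^iRp^j$, where the reduced word $R$ begins and ends with letters $q^{\pm1}$, and put $\sigma=i+j$. If $\sigma/\kappa\in m\Z$, replace $q$ by $qp^{-\sigma/\kappa}$. We may thus assume that $\sigma=0$ or $\sigma/\kappa\notin m\Z$.

Let $s=\sigma/(1-\kappa)$. We claim that if $\Fix(\psi)\neq\{1\}$, then $s\in m\Z$ and $\psi(qp^s)$ is conjugate to $qp^s$ or to a power of $p$. This condition is decidable, and when it holds Lemma~\ref{lem:typeI} applies to the basis $p,qp^s$.

Let $1\neq x\in\Fix(\psi)$. As $\kappa\neq1$, the element $x$ is not conjugate in $J$ to a power of $p^m$. So it is conjugate in $J$ to a cyclically reduced word $\prod_tq^{\eta_t}p^{n_t}$, with $\eta_t=\pm1$, $n_t\in m\Z$, and indices read cyclically. Applying $\psi'$ shows that this word is conjugate in $L$ to
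\begin{equation}\label{eq:cyclic}
\prod_tR^{\eta_t}p^{n'_t},\qquad n'_t=\kappa n_t+\sigma\,\frac{\eta_t+\eta_{t+1}}2.
\end{equation}
Here $n'_t=0$ only if $\sigma=n_t=0$.

If $\sigma=0$ and either all $n_t$ vanish or $R$ is conjugate to a power of $p$, the claim holds. In the other cases we count the letters $q^{\pm1}$. If $\sigma\neq0$, there is no cancellation in \eqref{eq:cyclic}, so $R=q^{\pm1}$. If $\sigma=0$, write $R=uR_0u^{-1}$ without cancellation, with $R_0$ cyclically reduced. Then $R_0$ contains a letter $q^{\pm1}$, and so does $u$ unless it is empty. Each maximal power $q^d$ becomes $uR_0^du^{-1}$, and there is no further cancellation. Again $R=q^{\pm1}$.

Hence \eqref{eq:cyclic} is a cyclic permutation of the original word. The finite set $\{n_t\mid\eta_t\neq\eta_{t+1}\}$ of nonzero integers is invariant under multiplication by $\kappa$, so it is empty. After inverting $x$ if necessary, all $\eta_t$ equal $1$, and $R=q$. The finite set of all $n_t$ is then invariant under $z\mapsto\kappa z+\sigma$, so it is $\{s\}$. Thus $s\in m\Z$, and $\psi(qp^s)$ is conjugate to $qp^{\kappa s+\sigma}=qp^s$.
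\end{proof}

\subsection{Iterated domains and images}

Let $H$ be a subgroup of rank two of a finitely generated free group $F$, and let $\theta\colon H\to F$ be injective. For $k\geq1$, let $D_k$ and $E_k$ be the domain and image of $\theta^k$. Thus
\[
D_1=H,\qquad D_{k+1}=\theta^{-1}(D_k\cap E_1),\qquad \theta^k(D_{k+l})=E_k\cap D_l.
\]
Both chains are descending and computable, and their terms have rank at most two by (F1). Replacing $\theta$ by $\theta^{-1}$ interchanges them. Each of the restrictions
\begin{equation}\label{eq:restrictions}
\theta\colon D_{k+1}\to D_k,\qquad\theta^{-1}\colon E_{k+1}\to E_k
\end{equation}
has fixed subgroup $\Fix(\theta)$.

A \emph{splitting} of a free group $L$ of rank two is a minimal action on a nontrivial simplicial tree $T$, without inversions and with trivial edge stabilizers. Its vertex stabilizers are cyclic or trivial. So a subgroup $J\leq L$ of rank two has a minimal subtree $T_J$. Let $|J|_T$ be the number of $J$-orbits of edges in $T_J$. Call $J$ \emph{thin} in $L$ if $|J|_T=1$ for some splitting $T$ of $L$.

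Collapsing all orbits of edges but one gives the following facts. In any splitting of $L$, each $L$-orbit of edges contains at least one $J$-orbit of edges of $T_J$. If $J$ is not thin, it contains at least two.

\begin{lemma}\label{lem:thin}
Suppose that all $D_k$ have rank two. Then for some $k$, either $D_{k+6}$ is thin in $D_k$ or $E_{k+6}$ is thin in $E_k$.
\end{lemma}

\begin{proof}
Suppose not. For $J\leq F$, let $\Gamma(J)$ be its Stallings core graph without basepoint. An \emph{arc} is a maximal reduced path whose interior vertices have degree two. Each $\Gamma(E_k)$ has at most three arcs.

Applying $\theta^k$ shows that $E_k\cap D_6$ is not thin in $E_k$. So each edge of $\Gamma(E_k)$, and hence each arc, has at least two lifts to $\Gamma(E_k\cap D_6)$. This graph embeds in the fibre product of $\Gamma(E_k)$ and $\Gamma(D_6)$. Therefore the label of each arc can be read from two different vertices of $\Gamma(D_6)$. Equivalently, it can be read off the diagonal in the fibre product of $\Gamma(D_6)$ with itself. By (F1), every off-diagonal component has rank at most one. Hence there is a constant $C$, independent of $k$, such that every arc of $\Gamma(E_k)$ has a label
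\begin{equation}\label{eq:arc}
uc^tv,\qquad |u|,|c|,|v|\leq C.
\end{equation}

The graph $\Gamma(E_{k+6})$ has at least twice as many edges as $\Gamma(E_k)$. So we can fix $k$ such that $\Gamma=\Gamma(E_k)$ has an arc $\alpha$ of length at least $2C$. A \emph{circuit} is a cyclically reduced closed path that is not a proper power, taken up to rotation and reversal. Call it \emph{periodic} if its label is a power of a word of length at most $C$.

By the Fine--Wilf theorem, two bi-infinite words with periods at most $C$ are equal if they agree in $2C$ consecutive positions. Since $\Gamma$ is folded, $\alpha$ has at most one extension to a bi-infinite path with such a label. A reduced bi-infinite path is never a shift of its own reverse. It follows that the periodic circuits, taken together, traverse $\alpha$ at most once.

Consequently $E_k$ has a splitting $T$ in which all periodic circuits are elliptic. If none traverses $\alpha$, take the splitting dual to an edge of $\alpha$. If a periodic circuit $\gamma$ traverses $\alpha$ once, the complement of the interior of $\alpha$ is connected, with fundamental group $\langle\gamma'\rangle$. In this case take the splitting $E_k=\langle\gamma\rangle*\langle\gamma'\rangle$.

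Let $l\geq k$. Reading a word $c$ defines a partial injection on the vertices of $\Gamma$. So by \eqref{eq:arc}, each arc of $\Gamma(E_l)$ maps to a path in $\Gamma$ consisting of a bounded path, a possibly empty power of a periodic circuit, and another bounded path. The bounds do not depend on $l$. Fix an equivariant map from the universal cover of $\Gamma$ to $T$. There are finitely many periodic circuits and all are elliptic, so the map sends the endpoints of each lifted arc to points a bounded distance apart. Thus $T$ has an $E_l$-invariant subtree made of at most three orbits of segments of bounded length, and $|E_l|_T$ is bounded. This contradicts $|E_{l+6}|_T\geq2|E_l|_T$.
\end{proof}

\begin{proposition}\label{prop:special}
Suppose that all $D_k$ have rank two and that both chains $(D_k)$ and $(E_k)$ are strictly descending. Then one of the maps \eqref{eq:restrictions} is special.
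\end{proposition}

\begin{proof}
By Lemma~\ref{lem:thin} and symmetry, we may assume that $|D_{k+6}|_T=1$ for a splitting $T$ of $D_k$. Then $|D_{k+j}|_T=1$ for $0\leq j\leq6$. We first find $l$ and a basis $p,q$ of $D_l$ such that
\[
D_{l+j}=\langle p^{m_j},q^{n_j}\rangle\qquad(0\leq j\leq3)
\]
with $m_j,n_j\geq1$. The quotient $T_{D_{k+3}}/D_{k+3}$ is a segment or a loop. If it is a segment, take $l=k+3$, and let $p,q$ generate the stabilizers in $D_l$ of the ends of an edge of $T_{D_{k+6}}$. If it is a loop, take $l=k$. Let $p$ generate the stabilizer in $D_k$ of a vertex of $T_{D_{k+3}}$, and let $q\in D_{k+3}$ carry this vertex to an adjacent one. In this case all $n_j$ equal $1$.

Let $S$ be the Bass--Serre tree of $D_l=\langle p\rangle*\langle q\rangle$, and let $S'$ be the minimal subtree of $D_{l+2}$. Suppose that $y\in D_l$ has a nontrivial power in $D_{l+2}$. If $y$ is elliptic, its fixed vertex lies in $S'$. If $y$ is hyperbolic, its axis lies in $S'$. It then carries an edge of $S'$ to an edge of $S'$, so $y\in D_{l+2}$.

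If $\theta(p^{m_1})$ and $\theta(q^{n_1})$ are both elliptic in $S$, then $\theta\colon D_{l+1}\to D_l$ is of type (I). Otherwise we may assume that $\theta(q^{n_1})$ is hyperbolic. Its power $\theta(q^{n_3})$ lies in $D_{l+2}$, so $\theta(q^{n_1})\in D_{l+2}$ and $q^{n_1}\in D_{l+3}$. Hence $n_1=n_2=n_3$, and strict descent gives $m_1<m_2<m_3$.

Now $y=\theta(p^{m_2})$ lies in $D_{l+1}\setminus D_{l+2}$ and has a nontrivial power in $D_{l+2}$. It therefore fixes a vertex of $S'$, and an element of $D_{l+2}$ conjugates it into $\langle p^{m_1}\rangle$ or $\langle q^{n_1}\rangle$. The conjugate is not in $D_{l+2}$, so it lies in $\langle p^{m_1}\rangle\setminus\langle p^{m_2}\rangle$. Thus $\theta\colon D_{l+2}\to D_{l+1}$ is of type (II) for the basis $p^{m_1},q^{n_1}$.
\end{proof}

\begin{proof}[Proof of Theorem~A]
Roots in free groups are unique, so in rank one it suffices to compare the images of a generator.

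Let $n=2$. If neither map is injective, both kill the commutator subgroup, and the equalizer is nontrivial. Otherwise assume that $h$ is injective. Put $H=h(F_2)$ and $\theta=gh^{-1}$, so that $\Fix(\theta)=h(\Eq(g,h))$. Whenever we know a cyclic subgroup containing $\Fix(\theta)$, it suffices to test a generator of its intersection with $H$. This settles the case in which $\theta$ is not injective, since its image is then cyclic.

If $\theta$ is injective, search simultaneously for one of the following:
\begin{enumerate}[label=(\roman*)]
\item an index $k$ such that $D_k$ has rank at most one;
\item an index $k$ such that $D_{k+1}=D_k$ or $E_{k+1}=E_k$, of rank two;
\item an index $k$ and a basis showing that one of the maps \eqref{eq:restrictions} is special.
\end{enumerate}
The search terminates by Proposition~\ref{prop:special}. Case (i) was just treated. In case (ii), one of the maps \eqref{eq:restrictions} is an endomorphism and (F2) applies. In case (iii), use Lemma~\ref{lem:typeI} or Lemma~\ref{lem:typeII}.

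For $n=3$, undecidability is Theorem~B. For $n>3$, extend its instances to $F_n=F_3*F_{n-3}$. Let $g$ kill the new generators, and let $h$ send them to new free generators of the target. Then $h$ remains injective and the equalizer is unchanged. Finally, embed the target in $F_2$.
\end{proof}

\section{Pairs of monomorphisms}

We first construct an isomorphism between subgroups of index two for which it is undecidable whether all iterates of an element are defined. For related simulations by self-similar groups, see \cite{BM20}.

\begin{lemma}\label{lem:iterates}
There are a finitely generated free group $G$, epimorphisms $\chi_1,\chi_2\colon G\to\Z/2$, and an isomorphism $\Phi\colon\ker\chi_1\to\ker\chi_2$ with the following property. Given $w\in\ker\chi_1\setminus\ker\chi_2$, it is undecidable whether $\Phi^j(w)$ is defined for all $j\geq0$.
\end{lemma}

\begin{proof}
By the universality of Conway's FRACTRAN \cite{Con87}, there are a modulus $M$, a set $I\subseteq\{0,\ldots,M-1\}$, and a partial map
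\[
C(Mr+i)=a_ir+b_i\qquad(r\in\N,\ i\in I),
\]
with $a_i,b_i\in\N$, such that it is undecidable whether all iterates of $C$ are defined at a given $\nu\geq1$.

Take letters $t$, $x_{ij}$ and $z_j$, for $i\in I$ and $j\in\Z/M$, and a primed copy $y'$ of each of these letters $y$. Let $G_0$ be the free group on all of them. Let $\chi$ be the exponent sum of $t$ modulo $2$. Put $U=\prod_ix_{i0}$ and $Z=Uz_0U^{-1}$. Define a transducer by
\[
\begin{array}{c|c|l}
y&\lambda(0,y)&\lambda(1,y)\\\hline
t&1&t\\
x_{ij}&x_{i,j+1}^{\,d_{ij}}&t^{2^{b_i}}\text{ if }j=i,\text{ and }1\text{ otherwise}\\
z_j&z_{j+1}&Z\text{ if }j\in I,\text{ and }t\text{ otherwise}
\end{array}
\]
where $d_{ij}=2^{a_i}$ if $j=M-1$ and $d_{ij}=1$ otherwise. On the primed letters put $\lambda(0,y')=y$ and $\lambda(1,y')=y'$.

The associated map $\theta\colon\ker\chi\to G_0$ satisfies $\theta(t^2)=t$, and $\theta(txt^{-1})=\lambda(1,x)$ for $x\in\ker\chi$. The primed letters make it surjective. Let $u_\nu=t^{2^\nu}Zt^{-2^\nu}$, and write $\nu=Mr+j$ with $0\leq j<M$. Then
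\[
\theta^\nu(u_\nu)=tVz_jV^{-1}t^{-1},\qquad V=\prod_ix_{ij}^{2^{a_ir}}.
\]
Hence $\theta^{\nu+1}(u_\nu)$ equals $u_{C(\nu)}$ if $j\in I$, and equals $t\notin\ker\chi$ otherwise. So all iterates of $\theta$ are defined at $u_\nu$ exactly when all iterates of $C$ are defined at $\nu$.

Let $G=G_0*\langle s\rangle$, and let $\pi\colon G\to G_0$ be the retraction killing $s$. Put $\chi_1=\chi\pi$, and let $\chi_2$ be the exponent sum of $s$ modulo $2$. The maps $\theta\pi\colon\ker\chi_1\to G_0$ and $\pi\colon\ker\chi_2\to G_0$ are epimorphisms from free groups of the same finite rank. By Nielsen reduction, each domain has a basis that maps to the basis of $G_0$ followed by trivial elements. Matching these bases gives an isomorphism $\Phi$ with $\pi\Phi=\theta\pi$. All iterates of $\Phi$ are defined at $w=su_\nu$ if and only if all iterates of $\theta$ are defined at $u_\nu$.
\end{proof}

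To turn termination into periodicity, we make the computation retrace its steps when it stops. This device is due to Lecerf \cite{Lec63}.

\begin{proof}[Proof of Theorem~C]
Keep the notation of the preceding proof. For $x\in G$ put
\begin{align*}
\varphi(e,x)&=s^{-e}\,\Phi(t^ext^{-e'})\,s^{e'},&e'&\equiv e+\chi_1(x),\\
\bar\varphi(e,x)&=t^{-e}\,\Phi^{-1}(s^exs^{-e'})\,t^{e'},&e'&\equiv e+\chi_2(x).
\end{align*}
Then $(\chi_1,\varphi)$ and $(\chi_2,\bar\varphi)$ are transducers. The maps $\varphi(e,\cdot)$ and $\bar\varphi(e,\cdot)$ are mutually inverse, and $\chi_2(\varphi(e,x))=\chi_1(x)$.

Let $\omega=\chi_1+\chi_2$, and let $F=G_1*\cdots*G_8$ be a free product of copies of $G$. The table defines a new transducer $(\chi,\lambda)$ on $F$, together with a homomorphism $\chi'\colon F\to\Z/2$.
\[
\begin{array}{l|cccccccc}
\text{factor containing }x&1&2&3&4&5&6&7&8\\\hline
\chi&\omega&0&\chi_1&0&\omega&0&\chi_2&0\\
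\text{element written}&x&x&\varphi(e,x)&x&x&x&\bar\varphi(e,x)&x\\
\text{its factor if }e=0&2&3&4&1&6&7&8&5\\
\text{its factor if }e=1&2&5&4&3&6&1&8&7\\\hline
\chi'&0&\omega&0&\chi_2&0&\omega&0&\chi_1
\end{array}
\]
Both rows of target factors are permutations, and they differ only where $\chi=0$. Also $\chi'(\lambda(e,x))=\chi(x)$. Reversing each rule therefore gives a transducer $(\chi',\lambda')$ such that $\lambda'(e,\cdot)$ is inverse to $\lambda(e,\cdot)$ on the factors, and hence on $F$. So $\theta=\lambda(0,\cdot)$ restricts to an isomorphism $\ker\chi\to\ker\chi'$ between subgroups of index two.

Place an element $w\in\ker\chi_1\setminus\ker\chi_2$ in $G_3$. Each word in its run is a single nontrivial syllable, and consecutive words lie in different factors. So Lemma~\ref{lem:run} applies. The run cycles through the factors $3,4,1,2$ in state $0$, applying $\Phi$ once in each cycle, for as long as the iterates lie in $\ker\chi_1$. If this continues forever, the iterates are distinct, because $\Phi$ is injective and $w$ is not in its image. Then $\Fix(\theta_w)=\{1\}$.

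Otherwise some $x=\Phi^j(w)$ with $j\geq1$ has $\chi_1(x)=1$, and hence $\omega(x)=1$. The state becomes $1$ when $x$ is read in $G_1$. The run passes through $G_2$ to $G_5$, where the state returns to $0$. It then cycles through $6,7,8,5$, applying $\Phi^{-1}$ in each cycle. The intermediate iterates have $\omega=0$, whereas $\omega(w)=1$. So when $w$ is reached in $G_5$, the run passes through $6,1,2$ and returns to $w\in G_3$ in state $0$. It is periodic, and $\Fix(\theta_w)\neq\{1\}$.

By Lemma~\ref{lem:iterates}, the theorem holds with $g=\theta$ and with $h$ the inclusion of $\ker\chi$.
\end{proof}

\section{An application to groups of integer matrices}

Fix an embedding $\rho\colon F(a,b)\to\SL_2(\Z)$. As in \cite[Section~6]{Car26}, we let pairs of matrices act on $M_2(\Z)\cong\Z^4$ by left and right multiplication.

\begin{proof}[Proof of Theorem~D]
Let $\theta\colon H\to F(a,b)$ be the map of Section~3, and let $H\cong F_3$ act on $M_2(\Z)$ by
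\[
x\cdot A=\rho(x)\,A\,\rho(\theta(x))^{-1}.
\]
Each of these linear maps has determinant one. If $x$ acts trivially, then $\rho(x)$ is scalar, so $x^2=1$ and hence $x=1$. The image $G\leq\SL_4(\Z)$ is therefore free of rank three.

The stabilizer of $\rho(w)$ in $H$ is $\Fix(\theta_w)$. Put $u_*=\rho(w(X_*))$ and $u=\rho(w(X(\nu)))$. By Theorem~\ref{thm:three}, $u$ has a nontrivial stabilizer exactly when $\nu\in\mathcal K$, and in that case $u\in Gu_*$. In particular $u_*$ has a nontrivial stabilizer, so $u\notin Gu_*$ when $\nu\notin\mathcal K$. Both problems are thus undecidable. Finally, two elements of $\Z^4$ are conjugate in $\Z^4\rtimes G$ if and only if they lie in the same $G$-orbit.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BM20} L.~Bartholdi and I.~Mitrofanov. The word and order problems for self-similar and automata groups. \emph{Groups Geom. Dyn.} 14 (2020), 705--728.

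\bibitem{BMV10} O.~Bogopolski, A.~Martino and E.~Ventura. Orbit decidability and the conjugacy problem for some extensions of groups. \emph{Trans. Amer. Math. Soc.} 362 (2010), 2003--2036.

\bibitem{BM16} O.~Bogopolski and O.~Maslakova. An algorithm for finding a basis of the fixed point subgroup of an automorphism of a free group. \emph{Internat. J. Algebra Comput.} 26 (2016), 29--67.

\bibitem{Car26} A.~Carvalho. The Post Correspondence Problem for free groups is undecidable. arXiv:2607.13951, 2026.

\bibitem{CL21} L.~Ciobanu and A.~D.~Logan. Variations on the Post Correspondence Problem for free groups. In \emph{Developments in Language Theory}, 2021. arXiv:2104.05772.

\bibitem{CL22} L.~Ciobanu and A.~D.~Logan. Fixed points and stable images of endomorphisms for the free group of rank two. \emph{J. Algebra} 591 (2022). arXiv:2009.04937.

\bibitem{Con87} J.~H.~Conway. FRACTRAN: a simple universal programming language for arithmetic. In \emph{Open Problems in Communication and Computation}, Springer, 1987, 4--26.

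\bibitem{EKR82} A.~Ehrenfeucht, J.~Karhum\"aki and G.~Rozenberg. The (generalized) Post correspondence problem with lists consisting of two words is decidable. \emph{Theoret. Comput. Sci.} 21 (1982), 119--144.

\bibitem{GT86} R.~Z.~Goldstein and E.~C.~Turner. Fixed subgroups of homomorphisms of free groups. \emph{Bull. London Math. Soc.} 18 (1986), 468--470.

\bibitem{GZ02} R.~I.~Grigorchuk and A.~\.Zuk. On a torsion-free weakly branch group defined by a three state automaton. \emph{Internat. J. Algebra Comput.} 12 (2002), 223--246.

\bibitem{Lec63} Y.~Lecerf. Machines de Turing r\'eversibles. \emph{C. R. Acad. Sci. Paris} 257 (1963), 2597--2600.

\bibitem{Log22} A.~D.~Logan. The equalizer conjecture for the free group of rank two. \emph{Q. J. Math.} 73 (2022). arXiv:2003.05270.

\bibitem{Mineyev12} I.~Mineyev. Submultiplicativity and the Hanna Neumann conjecture. \emph{Ann. of Math.} 175 (2012), 393--414.

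\bibitem{Min67} M.~L.~Minsky. \emph{Computation: Finite and Infinite Machines}. Prentice-Hall, 1967.

\bibitem{Mut22} J.~P.~Mutanguha. Constructing stable images. Preprint.

\bibitem{Nea15} T.~Neary. Undecidability in binary tag systems and the Post correspondence problem for five pairs of words. In \emph{STACS 2015}, LIPIcs 30, 649--661.

\bibitem{Four26} \emph{The Post Correspondence Problem with Four Pairs}. Preprint, arXiv:2612.09469, 2026.

\bibitem{Sta83} J.~R.~Stallings. Topology of finite graphs. \emph{Invent. Math.} 71 (1983), 551--565.

\bibitem{SV12} Z.~\v Suni\'c and E.~Ventura. The conjugacy problem in automaton groups is not solvable. \emph{J. Algebra} 364 (2012), 148--154.

\bibitem{Tar92} G.~Tardos. On the intersection of subgroups of a free group. \emph{Invent. Math.} 108 (1992), 29--36.

\end{thebibliography}

\end{document}
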